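\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\li}{\textnormal{li}}
\renewcommand{\Re}{\mathop{\rm Re}}
\renewcommand{\Im}{\mathop{\rm Im}}

\begin{document}

\title{Prime number races with and without linear independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The theory of prime number races rests on the Riemann hypothesis (RH) and on the hypothesis (LI) that the ordinates of the zeros are linearly independent over $\Q$. We show that LI is independent of RH together with Selberg's axioms for an $L$-function. Given any dense set of positive reals, we construct a function in the Selberg class that satisfies RH, has simple zeros, and has all of its ordinates in that set. Thus there are $L$-functions for which LI is a theorem, and others whose ordinates are all rational. We also show that linear relations among finitely many simple zeros can reverse Chebyshev's bias on a set of logarithmic density $1-\varepsilon$. The prime coefficients can be taken to be $1+o(1)$, or to be the signs of Chebyshev's race modulo $4$ after $O(x^{3/5})$ of the primes up to $x$ have changed teams.
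\end{abstract}

\maketitle

\section{Introduction}

Chebyshev observed in 1853 that primes congruent to $3$ modulo $4$ tend to outnumber those congruent to $1$, much as $\li(x)$ tends to exceed $\pi(x)$. The modern explanation of both biases is due to Rubinstein and Sarnak~\cite{RS}. For a set $\mathcal M$ of real numbers, put
\[
\delta(\mathcal M)=\lim_{x\to\infty}\frac1{\log x}\int_{\mathcal M\cap[2,x]}\frac{dt}t,
\qquad
\delta^*(\mathcal M)=\lim_{x\to\infty}\frac1{\log x}\sum_{p\in\mathcal M\cap[2,x]}\frac{\log p}p
\]
when the limits exist. Rubinstein and Sarnak proved that in each race the set $\mathcal M$ on which the underdog leads satisfies $0<\delta(\mathcal M)<\frac12$. Lichtman, Martin and Pomerance~\cite{LMP} proved that $\delta^*(\mathcal M)=\delta(\mathcal M)$. Both papers assume RH. They also assume LI, which says that the \emph{ordinates} (the positive imaginary parts of the nontrivial zeros) are linearly independent over $\Q$.

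A proof of RH for $\zeta(s)$ and for Dirichlet $L$-functions was announced in November 2026; see \cite{AC,Liu} for written accounts. That leaves LI. Martin and Ng~\cite{MN} and Devin~\cite{Dev} have shown that weaker forms of independence often suffice, but these are unproved too. Indeed, the first problem in the list~\cite{HKMN}, posed by Martin and Silberman, is to show that $\zeta(s)$ has one irrational ordinate. More is known over function fields, where the $L$-functions are polynomials. There Kowalski~\cite{Kow} proved independence for most members of certain families, and Cha~\cite{Cha} found examples in which it fails and the bias is reversed. As far as we know, LI has not been proved for any function in the Selberg class with infinitely many zeros.

It is natural to ask whether LI, or at least the bias that it explains, is forced by the Euler product, the functional equation and RH. We show that neither is forced, and also that LI is consistent with these properties. Our key result (Theorem~\ref{thm:key}) is that all the ordinates of a function in the Selberg class satisfying RH can be placed in any given dense set. This yields functions for which LI and the qualitative conclusions of \cite{RS,LMP} hold, and functions with no irrational ordinate (Theorem~\ref{thm:LI}). Unlike the hypothetical zeros used by Ford and Konyagin~\cite{FK} to obstruct races, our zeros lie on the critical line and belong to actual Euler products. With finitely many of them in arithmetic progressions, the underdog leads nearly all the time (Theorem~\ref{thm:reverse}). All of this can be done in an unweighted race between two sets of primes (Theorem~\ref{thm:teams}).

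The idea is that $1/\zeta(s+\frac12-i\gamma)$ is an Euler product with tiny coefficients and a simple zero at $\frac12+i\gamma$. A regularized product of such factors has a functional equation provided that the counting function of the numbers $\gamma$ solves a certain nonlinear integral equation. This equation has the shape of those introduced for the Bethe ansatz by Kl\"umper, Batchelor and Pearce~\cite{KBP} and by Destri and de Vega~\cite{DdV}. To move its roots one at a time, we use a Fourier uniqueness lemma in the manner of Ramos and Sousa~\cite{RaSo} and of Kulikov, Nazarov and Sodin~\cite{KNS}. Fourier interpolation was connected with zeta zeros in~\cite{BRS}. Euler products with prescribed zeros, but without a functional equation, were constructed by Seip~\cite{Seip}.

Finally, we should say what is not proved here. We do not decide LI for $\zeta(s)$, nor do we remove it from the theorems of \cite{RS,LMP} about the original races. We use RH for $\zeta(s)$ and for $L(s,\chi_{-4})$ as a cited result, and a reader may prefer to regard it as a hypothesis. The case $L=1$ of Theorem~\ref{thm:key}, which already shows that LI is independent of the axioms, needs only the theorem of~\cite{OAI} that $\zeta(s)\ne0$ for $\Re s>\frac78$.

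\section{A key result}

A Dirichlet series $F(s)=\sum a_F(n)n^{-s}$ is in the \emph{Selberg class}~\cite{Sel} if the following hold.
\begin{enumerate}
\item[(a)] We have $a_F(n)\ll_\varepsilon n^\varepsilon$, and $(s-1)^kF(s)$ is entire of finite order for some $k$.
\item[(b)] Some function $\Phi(s)=Q^s\prod_j\Gamma(\lambda_js+\mu_j)F(s)$, with $Q,\lambda_j>0$ and $\Re\mu_j\ge0$, satisfies $\Phi(s)=\omega\overline{\Phi(1-\bar s)}$ with $|\omega|=1$. The \emph{degree} of $F$ is $2\sum\lambda_j$.
\item[(c)] We have $\log F(s)=\sum b_F(n)n^{-s}$, where $b_F$ is supported on prime powers and $b_F(n)\ll n^\theta$ for some $\theta<\frac12$.
\end{enumerate}

Throughout, $s=\frac12+iz$, and $L(s)=\sum\chi(n)n^{-s}$ is one of $1$, $\zeta(s)$ and $L(s,\chi_{-4})$. Let $e_L\in\{0,1\}$ be the order of its pole at $s=1$. We call $F$ a \textbf{companion} of $L$ if it has the following properties.
\begin{itemize}
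\item It is in the Selberg class, has real coefficients, and has a pole of order $e_L$ at $s=1$.
\item The function $(s(s-1))^{e_L}\Phi(s)$ is an even entire function of $z$ of order at most $1$. Its zeros are real, simple and nonzero, with $O(\log(T+2))$ of them in each interval $[T,T+1]$, $T\ge0$.
\item We have $b_F(n)\ll1$ and $b_F(p^2)=\frac12\chi(p)^2+o(1)$.
\end{itemize}
So a companion satisfies RH. The last condition says that the squares of primes, which cause the bias, contribute to $F$ as they do to $L$.

\begin{theorem}\label{thm:key}
There is an absolute constant $d_0$ with the following property. For every real $d\ge d_0$ and every dense subset $\cS$ of $(0,\infty)$, there is a companion $F$ of $L$, of degree $d$, such that every ordinate of $F$ lies in $\cS$ and
\begin{equation}\label{eq:close}
a_F(p)=\chi(p)+O(p^{-2/5}).
\end{equation}
\end{theorem}

For $L\ne1$, the race attached to a companion $F$ is described by
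\[
E_F(x)=\frac{\log x}{\sqrt x}\bigg(\sum_{p\le x}a_F(p)-e_L\li(x)\bigg),
\qquad \mathcal M_F=\{x\ge2: E_F(x)>0\}.
\]
Thus $\mathcal M_F$ is the set on which the underdog leads. The usual contour integration gives
\[
\sum_{n\le x}b_F(n)\log n=e_Lx-\sum_{|\gamma|\le T}\frac{x^{1/2+i\gamma}}{1/2+i\gamma}+O\Big(\frac{x\log^2(xT)}T+\log x\Big),
\]
and the proper prime powers contribute $(1+o(1))\sqrt x$ to the left side. These facts and the bound for zeros in unit intervals are all that is used in \cite[Lemmas 2.1 and 2.2]{RS}. Therefore
\begin{equation}\label{eq:B2}
\lim_{T\to\infty}\limsup_{X\to\infty}\frac1X\int_1^X\bigg|E_F(e^t)+1+\sum_{|\gamma|\le T}\frac{e^{i\gamma t}}{1/2+i\gamma}\bigg|^2dt=0.
\end{equation}

Let $p_k$ be the $k$th prime. Choose positive rationals $r_k$ so that $\cS_1=\{r_k\sqrt{p_k}:k\ge1\}$ is dense in $(0,\infty)$. The set $\cS_1\cup\{1\}$ is linearly independent over $\Q$.

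\begin{lemma}\label{lem:density}
Let $F$ be a companion of $L\ne1$ whose ordinates consist of finitely many rationals and infinitely many elements of $\cS_1$. Then $\delta(\mathcal M_F)$ and $\delta^*(\mathcal M_F)$ exist and are equal.
\end{lemma}

\begin{proof}
By \eqref{eq:B2} and the Kronecker--Weyl theorem, $E_F$ has a limiting logarithmic distribution. It is the distribution of
\begin{equation}\label{eq:random}
-1+W+\sum_{\gamma\in\cS_1}\frac{2\cos\theta_\gamma}{\sqrt{1/4+\gamma^2}},
\end{equation}
where the sum is over ordinates of $F$, the variable $W$ comes from the rational ordinates, the angles $\theta_\gamma$ are uniform, and all these variables are independent. One summand has no atoms, so the distribution function is continuous. Also, $a_F(p)\ll1$ gives $E_F(x')=(1+o(1))E_F(x)+o(1)$ uniformly for $x\le x'\le x+x^{1/3}$. By \cite[Theorem 2.1]{LMP}, these two properties imply that $\delta$ and $\delta^*$ exist and agree on every set $\{x:E_F(x)>c\}$.
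\end{proof}

\begin{theorem}\label{thm:LI}
There is a companion of $L$ all of whose ordinates are rational. There is also a companion $F$ of $L$ that satisfies LI, and for which, if $L\ne1$,
\[
0<\delta(\mathcal M_F)=\delta^*(\mathcal M_F)<\tfrac12.
\]
Both may be taken to satisfy \eqref{eq:close}.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:LI} via Theorem \ref{thm:key}]
Take first $\cS=\Q_{>0}$ and then $\cS=\cS_1$. In the second case Lemma~\ref{lem:density} applies with $W=0$. The variable \eqref{eq:random} is symmetric about $-1$, and its support is $\R$ because $\sum1/\gamma$ diverges.
\end{proof}

\section{Proof of Theorem \ref{thm:key}}

We first fix some notation. Put $\alpha=\frac1{100}$ and $\ell(z)=\log(2+(\Re z)^2)$, so that $\ell(z\pm u)\ll\ell(z)\ell(u)$. The symbol $\int_+$ denotes integration from left to right along $\Im u=\alpha$. Let $\nu\in\{1,2\}$. We take $\nu=1$ for Theorem~\ref{thm:key}, and need $\nu=2$ only in Section~\ref{sec:teams}.

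Define $\eta(w)=\log(w\zeta(1+\nu w))$, with the branch that is real for $w>0$. Then
\begin{equation}\label{eq:eta}
\eta'(w)=\frac1w-\sum_n\frac{\nu\Lambda(n)}n\,n^{-\nu w}\qquad(\Re w>0).
\end{equation}
Since $\zeta(s)\ne0$ for $\Re s>\frac78$, the function $\eta$ is holomorphic for $\Re w\ge-5\alpha$. The partial fraction formula for $\zeta'/\zeta$ gives $\eta'(w)\ll\log(2+|\Im w|)$ there. By Cauchy's estimate, each higher derivative obeys the same bound for $\Re w\ge-4\alpha$. Put
\[
K(z)=\tfrac12\big(\eta'(iz)+\eta'(-iz)\big),\qquad K_u(z)=K(z-u)-K(z+u).
\]

Let $\cB$ be the real Banach space of odd holomorphic functions on $|\Im z|<2\alpha$ that are real on $\R$ and have finite norm $\|\beta\|=\sup|\beta'(z)|/\ell(z)$. The map $u\mapsto K_u$ is holomorphic from $|\Im u|<2\alpha$ into the complexification of $\cB$, and $\|K_u\|\ll\ell(u)$. For $D>0$, consider the open convex set
\[
\cU_D=\Big\{\varphi\in\cB:\ \inf_z\frac{\Re\varphi'(z)}{\ell(z)}>D\Big\}.
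\]
Lastly, for a real function $\kappa$, called a \emph{profile}, write
\[
\cD_\kappa(z)=\sum_n\frac{\nu\Lambda(n)}n\,\kappa(\nu\log n)\,n^{-i\nu z},
\qquad
\|\kappa\|_*=\sup_{t\ge1/2}e^{-\alpha t}\big(|\kappa(t)|+|\kappa'(t)|\big).
\]
As a function of $s$, this is a Dirichlet series supported on prime powers. The coefficient of $n^{-\nu s}$ is $\nu\Lambda(n)n^{\nu/2-1}\kappa(\nu\log n)$.

\subsection{The functional equation}

If $\varphi\in\cU_D$, then integration in the vertical direction gives
\begin{equation}\label{eq:decay}
|e^{2i\varphi(x+iy)}|\le(2+x^2)^{-2Dy}\qquad(0\le y<2\alpha).
\end{equation}
So for large $D$ we may define
\[
\Omega(u)=\log(1+e^{2i\varphi(u)}),\qquad
\cT\varphi=\frac1{2\pi i}\int_+\Omega(u)K_u\,du,\qquad
\kappa_\varphi(t)=\frac1{\pi i}\int_+\Omega(u)\sin(ut)\,du.
\]
The symmetry $\overline{\Omega(u)}=\Omega(-\bar u)$ shows that $\cT\varphi\in\cB$ and that $\kappa_\varphi$ is real. From now on, $D$ is a sufficiently large absolute constant.

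\begin{lemma}\label{lem:fixed}
For each $\Theta\in\cU_{D+1}$ there is a unique $\varphi\in\cU_D$ with
\begin{equation}\label{eq:fixed}
\varphi=\Theta+\cT\varphi.
\end{equation}
It satisfies $\|\varphi-\Theta\|\le\frac12$ and is a $C^1$ function of $\Theta$. The map $\Theta\mapsto\kappa_\varphi$ is bounded and Lipschitz for the norm $\|\cdot\|_*$.
\end{lemma}

\begin{proof}
On the line of integration, $\beta(u)\ll\|\beta\|(1+|u|)\ell(u)$ for $\beta\in\cB$. By \eqref{eq:decay} we may therefore differentiate twice under the integral sign. Thus $\cT$ is $C^1$ on $\cU_D$, with derivative
\begin{equation}\label{eq:Tprime}
\cT'\beta=\frac1\pi\int_+\frac{\beta(u)K_u}{1+e^{-2i\varphi(u)}}\,du.
\end{equation}
Both $\|\cT\varphi\|$ and $\|\cT'\|$ are $\ll\int_\R(1+|x|)\ell(x)^2(2+x^2)^{-2\alpha D}dx$, so both are at most $\frac12$. Hence $\varphi\mapsto\Theta+\cT\varphi$ halves distances on $\cU_D$ and preserves the closed unit ball about $\Theta$. This gives existence and uniqueness. The inverse function theorem gives the $C^1$ dependence, with derivative $(I-\cT')^{-1}$ of norm at most $2$. The same estimates apply to $\kappa_\varphi$ and $\kappa'_\varphi$, since $\sin(ut)$ and $\cos(ut)$ are at most $e^{\alpha t}$ in modulus.
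\end{proof}

The function $\varphi$ increases on $\R$. We define the \emph{roots} $\gamma_j=\gamma_j(\Theta)$ by $\varphi(\gamma_j)=\pi(j-\frac12)$ for $j\ge1$. They are $C^1$ functions of $\Theta$, and $O(\log(T+2))$ of them lie in $[T,T+1]$.

Given $\lambda\ge1$ and $R\ge0$, we use the gamma factor
\[
g(s)=(e^R\lambda^{-\lambda})^s\,\Gamma(\lambda(s+1)).
\]
Define $\vartheta\in\cB$ by $e^{2i\vartheta(z)}=g(s)/g(1-s)$. Stirling's formula gives, with an absolute implied constant,
\begin{equation}\label{eq:stirling}
\vartheta'(z)=R+\frac\lambda2\log\Big(\frac94+z^2\Big)+O(1)\qquad(|\Im z|<2\alpha).
\end{equation}

A \textbf{seed} is a pair $(Y,B)$ of the following kind. First, $Y$ is a multiset of positive reals with $O(\log(T+2))$ elements in each $[T,T+1]$. Second, $B$ is holomorphic for $\Im z<2\alpha$, with $B(-\bar z)=\overline{B(z)}$ and
\[
\|B\|_\circ:=|B(0)|+\sup_{\Im z<2\alpha}\frac{|B'(z)|}{\ell(z)}<\infty.
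\]
Write $\Pi_Y(z)=\prod_{y\in Y}(1-z^2/y^2)$, and let $Y_L=\{y_1,y_2,\dots\}$ be the multiset of ordinates of $L$ (empty if $L=1$). By RH and Hadamard's theorem, the completed form of $L$ is a nonzero constant times $\Pi_{Y_L}(z)$. To a seed we attach a function $H$ and a \emph{phase} $\Theta\in\cB$, namely
\[
H(s)=L(s)\frac{\Pi_Y(z)}{\Pi_{Y_L}(z)}e^{B(z)},\qquad
\Theta(z)=\vartheta(z)+\frac{B(z)-B(-z)}{2i}.
\]

\begin{lemma}\label{lem:FE}
Suppose a seed has phase $\Theta\in\cU_{D+1}$, and let $\varphi$ solve \eqref{eq:fixed}. Put $G=\exp\cD_{\kappa_\varphi}$ and $F=HG$. Let $\Xi(z)$ be the product of $F(s)$, $g(s)$, $(s(s-1))^{e_L}$ and the gamma factor of $L$. Then $\Xi$ extends to an even entire function of order at most $1$. Its zeros, with multiplicity, are the numbers $\pm y$ for $y\in Y$ and $\pm\gamma_j(\Theta)$ for $j\ge1$.
\end{lemma}

\begin{proof}
For $\Im z<-\alpha$, equation \eqref{eq:eta} and Fubini's theorem give $\cD_{\kappa_\varphi}=A+C$, where
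\begin{align*}
A(z)&=\frac1{2\pi}\int_+\Omega(u)\big(\eta'(iz-iu)-\eta'(iz+iu)\big)\,du,\\
C(z)&=\frac1{2\pi i}\int_+\Omega(u)\Big(\frac1{u-z}+\frac1{u+z}\Big)du.
\end{align*}
The function $A$ is holomorphic and $O(\ell(z))$ for $\Im z<2\alpha$, and
\[
A(z)-A(-z)=2i\cT\varphi(z)\qquad(|\Im z|<2\alpha).
\]
As $z$ moves up across the line $\Im z=-\alpha$, the pole $u=-z$ moves down across the contour. So the continuation of $C$ equals the same integral plus $\Omega(-z)$. It follows that $G$ is holomorphic for $\Im z<\alpha$, has no zeros with $\Im z<0$, and satisfies
\begin{equation}\label{eq:G}
G(z)=e^{A(z)+C(z)}\big(1+e^{-2i\varphi(z)}\big)\qquad(|\Im z|<\alpha).
\end{equation}
Here $C$ denotes the integral, which is even in this strip. The real zeros of $G$ are thus the numbers $\pm\gamma_j$, and they are simple. By \eqref{eq:fixed} and \eqref{eq:G},
\[
G(z)=e^{2i\cT\varphi(z)-2i\varphi(z)}G(-z)=e^{-2i\Theta(z)}G(-z).
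\]
Now $\Xi$ is a constant times $g(s)\Pi_Y(z)e^{B(z)}G(z)$. It is holomorphic for $\Im z<\alpha$, and by the definition of $\Theta$ it is even for $|\Im z|<\alpha$. So it extends to an even entire function with the stated zeros.

It remains to bound $G$ for $\Im z\le0$, since the other factors have growth of order at most $1$ there. If $-\frac34\alpha\le\Im z\le0$, then \eqref{eq:G} gives $G(z)\ll(2+|z|)^{O(1)}$. Moving the contour in the definition of $\kappa_\varphi$ to $\Im u=\alpha/2$ gives $\kappa_\varphi(t)\ll e^{\alpha t/2}$. So $\cD_{\kappa_\varphi}$ converges absolutely and is bounded for $\Im z\le-\frac34\alpha$.
\end{proof}

\subsection{Moving the zeros}

We next show that any finite set of roots can be moved freely. The only possible obstruction is removed by the following lemma.

\begin{lemma}\label{lem:unique}
Let $f$ and $m$ be real, odd, continuous and integrable on $\R$, with $m(x)=\int_\R f(t)\sin(xt)\,dt$ and $\int_\R|xm(x)|\,dx<\infty$. Suppose that $f$ has a zero in $(t,t+e^{-1-t/6}]$ for all large $t$, and that $m$ has a zero in $(x,x+1/(1500\log x)]$ for all large $x$. Then $m=0$.
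\end{lemma}

\begin{proof}
Let $I_k=\int|x^km(x)|\,dx$ and $J_j=\int|t^jf(t)|\,dt$, and rescale so that $I_0,J_0\le\frac12$. When these moments are finite, $|f^{(k)}|\le I_k$ and $|m^{(j)}|\le J_j$. If a real $C^k$ function $h$ has $k$ distinct zeros within distance $k\sigma$ of a point, then the remainder formula for polynomial interpolation bounds $|h|$ at that point by
\[
\frac{(k\sigma)^k}{k!}\sup|h^{(k)}|\le(e\sigma)^k\sup|h^{(k)}|.
\]
Our bounds for the gaps between zeros are decreasing, and $1500>180e^2$. Hence there are $t_0$ and $x_0$ such that, for all $j,k\ge1$,
\begin{equation}\label{eq:interp}
|f(t)|\le e^{-kt/6}I_k\quad(t\ge t_0),\qquad
|m(x)|\le\frac{J_j}{(180e\log x)^j}\quad(x\ge x_0).
\end{equation}

Fix $X\ge\max(3,x_0,e^{t_0},I_1)$, and suppose that $I_k\le X^k$, as is true for $k=1$. Then
\begin{equation}\label{eq:fsmall}
|f(t)|\le e^{-kt/12}\qquad(t\ge12\log X),
\end{equation}
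and so $J_j\le(12\log X)^j+24(12j/k)^j$. Given $x\ge X$, take $j=\lceil4k\log x\rceil$, so that $4\le j\le5k\log x$. Then $J_j\le25(60\log x)^j\le(180\log x)^j$, and \eqref{eq:interp} gives
\begin{equation}\label{eq:msmall}
|m(x)|\le e^{-j}\le x^{-4k}\qquad(x\ge X).
\end{equation}
Consequently $I_{2k}\le\frac12X^{2k}+1\le X^{2k}$. By induction, \eqref{eq:fsmall} and \eqref{eq:msmall} hold whenever $k$ is a power of $2$. So $f$ and its Fourier transform both have compact support, and therefore vanish.
\end{proof}

A \textbf{tweak} of a seed adds $tq^{-iz}$ to $B$, where $t$ is real and $q=n^\nu$ for a prime power $n$. It multiplies $H$ by $\exp(t\sqrt q\,q^{-s})$ and subtracts $t\sin(z\log q)$ from the phase. Its \emph{size} is $\|tq^{-iz}\|_\circ+|t|q$.

\begin{lemma}\label{lem:move}
Let $\Theta^*\in\cU_{D+1}$ and $N\ge1$, and write $\vec\gamma=(\gamma_1,\dots,\gamma_N)$. There are $r,C_1>0$ with the following property. If a seed has phase $\Theta$ with $\|\Theta-\Theta^*\|<r$, and if $|v-\vec\gamma(\Theta)|<r$, then $N$ tweaks of total size at most $C_1|v-\vec\gamma(\Theta)|$ change $\vec\gamma$ to $v$.
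\end{lemma}

\begin{proof}
We work at $\Theta^*$. The derivative of $\gamma_j$ in the direction $\beta\in\cB$ is
\[
-\big((I-\cT')^{-1}\beta\big)(\gamma_j)/\varphi'(\gamma_j).
\]
By the inverse function theorem with parameters, it suffices to show that the derivatives of $\vec\gamma$ in the directions $\sin(z\log q)$ span $\R^N$. Suppose then that
\[
\cL(\beta)=\sum_{j\le N}c_j\big((I-\cT')^{-1}\beta\big)(\gamma_j)
\]
vanishes in all these directions, where the $c_j$ are real. We must show that every $c_j$ is $0$. Extend $\cL$ to the complexification of $\cB$, and define
\[
f(t)=\cL(\sin tz),\qquad m(u)=\cL(K_u).
\]
Both functions are odd and real on $\R$. Also $m$ is holomorphic and $O(\ell(u))$ for $|\Im u|<2\alpha$. The identity $(I-\cT')^{-1}=I+(I-\cT')^{-1}\cT'$ and \eqref{eq:Tprime} give
\begin{equation}\label{eq:dual}
\cL(\beta)=\sum_{j\le N}c_j\beta(\gamma_j)+\frac1\pi\int_+\frac{\beta(u)m(u)}{1+e^{-2i\varphi(u)}}\,du.
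\end{equation}

We first show that $m$ is the sine transform of $f$. By \eqref{eq:decay} and \eqref{eq:dual}, the function $f$ is $C^4$, with $f^{(k)}(t)\ll e^{\alpha|t|}$ for $k\le4$. It vanishes at $\nu\log n$ for every prime power $n$. Ingham~\cite{Ing} proved that $p_{k+1}-p_k\ll p_k^{5/8+\varepsilon}$, so the zeros of $f$ are as dense as Lemma~\ref{lem:unique} requires. By Rolle's theorem, each $f^{(k)}$ with $k\le3$ has a zero within $O(e^{-t/6})$ of any large $t$. Hence $f^{(k)}(t)\ll e^{(\alpha-1/6)|t|}$ for $k\le3$.

Put $h_w(z)=(\eta'(w-iz)-\eta'(w+iz))/2i$. Then $\cL(h_w)$ is holomorphic for $\Re w>-2\alpha$. When $\Re w$ is large, \eqref{eq:eta} gives
\[
h_w(z)=\int_0^\infty e^{-wt}\sin(tz)\,dt-\sum_n\frac{\nu\Lambda(n)}{n^{1+\nu w}}\sin(\nu z\log n),
\]
with convergence in norm. Since $\cL$ kills every term of the sum,
\[
\cL(h_w)=\int_0^\infty e^{-wt}f(t)\,dt.
\]
This persists for $\Re w=0$ by analytic continuation. As $K_u=i(h_{iu}-h_{-iu})$, we obtain $m(x)=\int_\R f(t)\sin(xt)\,dt$ for real $x$. Three integrations by parts give $m(x)\ll|x|^{-3}$.

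Next we evaluate $m$ at the roots. For $l\ge1$ and $\sigma>0$, let
\[
\beta(u)=e^{-(u-\gamma_l)^2/\sigma^2}-e^{-(u+\gamma_l)^2/\sigma^2}.
\]
This is an integral of the functions $\sin(tu)$ against a weight with Gaussian decay. So Fourier inversion gives $\cL(\beta)=\frac1{2\pi}\int_\R\beta m$. On the other hand, $1/(1+e^{-2i\varphi})=\frac12(1+i\tan\varphi)$, and $\beta m\tan\varphi$ is odd. The residue theorem in the strip $|\Im u|\le\alpha$ therefore gives
\[
\frac1\pi\int_+\frac{\beta(u)m(u)}{1+e^{-2i\varphi(u)}}\,du
=\frac1{2\pi}\int_\R\beta m-\sum_{j\ge1}\frac{\beta(\gamma_j)m(\gamma_j)}{\varphi'(\gamma_j)}.
\]
(Take the vertical sides through real points $x$ with $\varphi(x)\in\pi\Z$. On them $\varphi(u)-\varphi(x)$ stays in a fixed cone about the imaginary axis, so $\tan\varphi$ is bounded.) The two integrals over $\R$ cancel in \eqref{eq:dual}. Setting $c_j=0$ for $j>N$ and letting $\sigma\to0$, we find that
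\[
m(\gamma_l)=c_l\varphi'(\gamma_l)\qquad(l\ge1).
\]

Thus $m$ vanishes at all but finitely many roots. Since $\varphi'(x)\ge2D\log x$ and $D$ is large, Lemma~\ref{lem:unique} applies. So $m=0$, and every $c_l$ is $0$.
\end{proof}

\subsection{The construction}

We need two more operations on seeds. For $y>0$, put $B_y(z)=2\log y-\eta(iz-iy)-\eta(iz+iy)$ and $\kappa_y(t)=-2\cos(yt)/t$. Then
\[
\Big(1-\frac{z^2}{y^2}\Big)e^{B_y(z)}=\frac1{\zeta(1+i\nu(z-y))\,\zeta(1+i\nu(z+y))}=\exp\cD_{\kappa_y}(z)
\qquad(\Im z<0).
\]
The \textbf{insertion} of $y$ adds $y$ to $Y$ and $B_y$ to $B$. It multiplies $H$ by $\exp\cD_{\kappa_y}$, and it changes the derivative of the phase by
\begin{equation}\label{eq:insert}
-K(z-y)-K(z+y).
\end{equation}
The \textbf{shift} of $y\in Y$ to $y'$ replaces one copy of $y$ by $y'$ and adds $B_{y'}-B_y$ to $B$. It multiplies $H$ by $\exp\cD_{\kappa_{y'}-\kappa_y}$. Its \emph{size} is
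\[
|y'-y|+\|B_{y'}-B_y\|_\circ+\|\kappa_{y'}-\kappa_y\|_*,
\]
which tends to $0$ as $y'\to y$. A shift or tweak changes the phase by at most its size. A sequence of them with summable sizes produces a seed in the limit.

\begin{proposition}\label{prop:build}
Let $\nu=1$, let $\cS$ be dense in $(0,\infty)$, and let $Y_0$ be a finite set of positive reals. Suppose that inserting the elements of $Y_0$ into $(Y_L,0)$ gives a seed with phase $\Theta_0\in\cU_{D+2}$. Then there is a companion $F$ of $L$, of degree $\deg L+2\lambda$ and satisfying \eqref{eq:close}, whose ordinates are
\begin{enumerate}
\item[(i)] the elements of $Y_0$,
\item[(ii)] numbers $y_j'\in\cS$ with $|y_j'-y_j|\le1$, and
\item[(iii)] the roots $\gamma_j(\Theta)\in\cS$ of a phase $\Theta$ with $\|\Theta-\Theta_0\|\le1$.
\end{enumerate}
\end{proposition}

\begin{proof}
We proceed in stages. Stage $N$ has total size at most $2^{-N}$, so the phase stays in $\cU_{D+1}$. Suppose that $y_j'$ and $\gamma_j$ have been given their final values for $j<N$. Apply Lemma~\ref{lem:move} at the current phase. Shift $y_N$ to a nearby point $y_N'\in\cS$, unless $L=1$. Then use tweaks to return $\gamma_1,\dots,\gamma_{N-1}$ to their final values and to move $\gamma_N$ to a nearby point of $\cS$. Since $\cS$ is dense, we can make the total size at most $2^{-N}$, while keeping all final values distinct and outside $Y_0$.

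Let $F=HG$ be the function that Lemma~\ref{lem:FE} attaches to the limiting seed. The roots are continuous in the phase, so $F$ has the stated ordinates, and its nontrivial zeros are simple. The lemma also gives the functional equation and the finite order. Since $\Xi$ does not vanish at $s=1$, the pole of $F$ there has order $e_L$, and there are no other poles.

The series $\log(F/L)$ is the sum of the tweaks and of some $\cD_\kappa$ with $\|\kappa\|_*<\infty$. So its coefficients are real, supported on prime powers, and $O(n^{-2/5})$. This gives \eqref{eq:close} and the conditions on $b_F$. It also gives $|a_F(p^k)|\le\exp O(\sum_{j\ge1}p^{-2j/5})\ll1$, whence $a_F(n)\ll n^\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Take $Y_0=\emptyset$, $R=0$ and $\lambda=(d-\deg L)/2$. By \eqref{eq:stirling}, the phase $\Theta_0=\vartheta$ lies in $\cU_{D+2}$ once $d$ exceeds an absolute constant. Now apply Proposition~\ref{prop:build}.
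\end{proof}

\section{The reversed race}

By \eqref{eq:B2}, the function $E_F$ always has mean $-1$. Under LI its distribution is symmetric about this mean, and that is why the underdog leads less than half the time. Without LI, the mean can be accounted for by rare large losses.

\begin{theorem}\label{thm:reverse}
Let $L\ne1$ and $\varepsilon>0$. There is a companion $F$ of $L$, satisfying \eqref{eq:close}, for which
\[
\delta(\mathcal M_F)=\delta^*(\mathcal M_F)>1-\varepsilon.
\]
Only finitely many of its ordinates occur in any nontrivial linear relation over $\Q$.
\end{theorem}

Let $M$ be a large integer, and put
\[
P=M^{11/10},\quad T=M^{1/5},\quad \lambda=M^{19/10},\quad R=\tfrac12MP,\quad
T_j=T\sqrt{M/j-1}\quad(1\le j<M).
\]
Choose rationals $\delta_j$ with $P_j:=2\pi/\delta_j\in[P,P+1]$ such that the sets $\delta_j\Z\cap(0,T_j]$ are disjoint. This is possible because each choice has to avoid only finitely many values. Let $Y_0$ be the union of these sets. Implied constants in this section do not depend on $M$.

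\begin{lemma}\label{lem:phase}
Let $\nu\in\{1,2\}$. The phase obtained by inserting $Y_0$ into $(Y_L,0)$ satisfies
\begin{equation}\label{eq:phase}
\Theta_0'(z)=\frac{MP}2\,\frac{z^2}{T^2+z^2}+\frac\lambda2\log\Big(\frac94+z^2\Big)+O\big(M^{9/5}\ell(z)\log M\big)
\end{equation}
for $|\Im z|<2\alpha$. In particular, $\Theta_0\in\cU_{D+2}$ when $M$ is large.
\end{lemma}

\begin{proof}
By \eqref{eq:insert}, the difference $\vartheta'(z)-\Theta_0'(z)$ is the sum over $j$ of
\[
\sum_{0<|k|\le T_j/\delta_j}K(z-k\delta_j)=\frac P{2\pi}\int_{-T_j}^{T_j}K(z-y)\,dy+O\big((1+T_j)\ell(z)\log M\big).
\]
Here we compared the sum with the integral using $K,K'\ll\ell$ and $1/\delta_j=P/2\pi+O(1)$. The errors are acceptable, since $\sum_jT_j\ll MT$.

For $y\ne0$, the number of $j$ with $T_j\ge|y|$ is $\lfloor w(y)\rfloor$, where $w(y)=MT^2/(T^2+y^2)$. Removing the floor costs
\[
\ll P\ell(z)\int_\R\min(1,w(y))\ell(y)\,dy\ll PT\sqrt M\,\ell(z)\log M=M^{9/5}\ell(z)\log M.
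\]
Poisson's integral formula for a half-plane, together with \eqref{eq:eta}, gives
\[
\frac P{2\pi}\int_\R K(z-y)w(y)\,dy=\frac{MPT}4\big(\eta'(T+iz)+\eta'(T-iz)\big)=\frac{MP}2\,\frac{T^2}{T^2+z^2}+O(1).
\]
Now \eqref{eq:phase} follows from \eqref{eq:stirling}. The real part of its first term is at least $-MP/T^2=-M^{17/10}$. So $\Re\Theta_0'(z)\ge\lambda\ell(z)/3$ for large $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reverse}]
Apply Proposition~\ref{prop:build} with this $Y_0$ and with $\cS=\cS_1$. Only elements of $Y_0$ can occur in a linear relation, and the two densities exist and agree by Lemma~\ref{lem:density}. Write
\[
E_F(e^t)=-1+\sum_{j<M}W_j(t)+U(t),\qquad
W_j(t)=-\sum_{0<|k|\le T_j/\delta_j}\frac{e^{ik\delta_jt}}{1/2+ik\delta_j}.
\]

There are at most $2\varphi(x)/\pi$ roots up to $x$, and $\|\varphi-\Theta_0\|\le2$. By \eqref{eq:B2} and \eqref{eq:phase}, the mean square of $U$ is therefore
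\[
\ll1+\int_0^\infty\frac{\varphi'(x)}{1/4+x^2}\,dx\ll\frac{MP}T+\lambda\ll M^{19/10}.
\]
So $|U(t)|\le M$ outside a set of $t$ of upper density $O(M^{-1/10})$.

For $0<t<P_j$ we have the Fourier expansion
\[
\sum_{k\in\Z}\frac{e^{ik\delta_jt}}{1/2+ik\delta_j}=\frac{P_je^{-t/2}}{1-e^{-P_j/2}}.
\]
The term $k=0$ equals $2$. Let $\langle x\rangle$ be the distance from $x$ to the nearest integer. By partial summation, the terms with $|k|\delta_j>T_j$ contribute $O(1/(T_j\langle t/P_j\rangle))$. Discard those $t$ for which $\langle t/P_j\rangle<M^{-21/20}$ for some $j$. They form a set of upper density at most $2M^{-1/20}$. The remaining $t$ are at distance at least $M^{1/20}$ from each $P_j\Z$, and so
\[
W_j(t)=2+O(M^{-2})+O\Big(\frac1{T_j\langle t/P_j\rangle}\Big).
\]
On the remaining set, the sum over $j$ of the last error term has mean
\[
\ll\log M\sum_j\frac1{T_j}\ll\frac{M\log M}T.
\]
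So this sum is at most $M/2$ outside a set of upper density $O(T^{-1}\log M)$.

Outside the three exceptional sets, $E_F(e^t)\ge2(M-1)-\frac32M-2>0$. Their total upper density tends to $0$ as $M\to\infty$.
\end{proof}

\section{The Chebyshev race}\label{sec:teams}

So far each prime has carried a real weight. We now show that the weights can be exactly $\pm1$, so that $E_F$ compares the counting functions of two sets of primes. In this section $\chi=\chi_{-4}$ and $\nu=2$.

\begin{theorem}\label{thm:teams}
For $L=L(s,\chi)$, Theorems \ref{thm:key}, \ref{thm:LI} and \ref{thm:reverse} remain true with \eqref{eq:close} replaced by the following statement. We have $a_F(p)=\pm\chi(p)$ for every prime $p$, with the minus sign occurring for $O(x^{3/5})$ primes up to $x$, and
\begin{equation}\label{eq:teams}
F(s)=\prod_p\Big(1-\frac{a_F(p)}{p^s}\Big)^{-1}\exp\sum_n\frac{c(n)}{n^{2s}},
\end{equation}
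where $c(n)$ is real, supported on prime powers, and $O(n^{-3/100})$.
\end{theorem}

With $\nu=2$, the tweaks and the series $\cD_\kappa$ involve only squares, so they leave $a_F(p)$ alone. However, the coefficients of $\cD_\kappa$ are now too large. We trade them, one block $I_j=(e^j,e^{j+1}]$ at a time, for changes of sign at primes.

\begin{lemma}\label{lem:flip}
Suppose that $\|\kappa\|_*\le C_0$ and that $j$ is large in terms of $C_0$. There is a set $\mathcal P_j$ of at most $e^{3j/5}$ primes in $I_j$ such that
\[
B^{(j)}(z)=\sum_{p\in\mathcal P_j}\log\frac{1-\chi(p)p^{-s}}{1+\chi(p)p^{-s}}-\sum_{n^2\in I_j}\frac{2\Lambda(n)\kappa(2\log n)}{n^{2s}}
\]
satisfies $\|B^{(j)}\|_\circ\ll_{C_0}e^{-6\alpha j}$.
\end{lemma}

\begin{proof}
By Cauchy's estimate, it suffices to arrange that $B^{(j)}(z)\ll e^{-6\alpha j}\ell(z)$ for $\Im z\le3\alpha$. For $p\in I_j$, put
\[
\omega_p=\kappa(\log p)\frac{\log p}{\sqrt p},\qquad \sigma_p=C_0p^\alpha\frac{\log p}{\sqrt p},
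\]
so that $|\omega_p|\le\sigma_p\le1$. Place the primes in $\mathcal P_j$ independently, with probabilities $\frac12(\sigma_p-\chi(p)\omega_p)$. Since $\sum\sigma_p\ll e^{(1/2+\alpha)j}$, the bound on $\#\mathcal P_j$ holds with probability $1-o(1)$. Let $\xi_p=-2\chi(p)$ for $p\in\mathcal P_j$, and $\xi_p=0$ otherwise. Then $\mathbb E\xi_p=\omega_p-\chi(p)\sigma_p$, and the first sum in $B^{(j)}$ equals $\sum\xi_pp^{-s}+O(e^{-j/3})$.

We begin with the mean. By RH, for real $x$ and $v\ge2$, the quantities
\[
\sum_{n\le v}\Lambda(n)n^{-ix}-\int_1^vw^{-ix}\,dw\qquad\text{and}\qquad\sum_{n\le v}\Lambda(n)\chi(n)n^{-ix}
\]
are $O(v^{1/2}\log^2(v(2+|x|)))$. They are also $O(v)$. Taking the geometric mean shows that they are $O(v^{4/5}\ell(x))$, and this remains true if $n$ is restricted to primes. Put $V(z)=\int_j^{j+1}\kappa(t)e^{-izt}\,dt$. Partial summation now gives, uniformly for $\Im z\le3\alpha$,
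\begin{align*}
\sum_{p\in I_j}\frac{\mathbb E\xi_p}{p^s}&=V(z)+O\big(e^{(4\alpha-1/5)j}\ell(z)\big),\\
\sum_{n^2\in I_j}\frac{2\Lambda(n)\kappa(2\log n)}{n^{2s}}&=V(z)+O\big(e^{(4\alpha-1/10)j}\ell(z)\big).
\end{align*}
The main terms cancel, and $4\alpha-\frac1{10}=-6\alpha$.

For the fluctuation, let $S(v,x)=\sum_{e^j<p\le v}(\xi_p-\mathbb E\xi_p)p^{-ix}$ for $v\in I_j$. Its terms are bounded and have total variance $O(e^{(1/2+\alpha)j})$. So $\exp(\pm e^{-j/3}\Re S)$ and $\exp(\pm e^{-j/3}\Im S)$ have expectation at most $2$. By Markov's inequality,
\[
\mathbb P\big(|S(v,x)|>2e^{j/3}(4j+\ell(x))\big)\le\frac{8e^{-4j}}{2+x^2}.
\]
The sum of the right side over integers $v\in I_j$ and $x\in e^{-2j}\Z$ is $O(e^{-j})$. Also $\partial S/\partial x\ll e^j$. Thus, with probability $1-o(1)$, we have $S(v,x)\ll je^{j/3}\ell(x)$ for all $v$ and $x$. Partial summation then bounds $\sum(\xi_p-\mathbb E\xi_p)p^{-s}$ by $O(je^{(3\alpha-1/6)j}\ell(z))$, which suffices.
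\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:teams}]
It is enough to prove Proposition~\ref{prop:build} for $\nu=2$ with the new conclusion, since the three theorems were deduced from it without using the value of $\nu$.

Start from the seed with phase $\Theta_0$. All our operations together will have size at most $1$. At any moment, define the \emph{current profile} to be $\kappa_\varphi$ plus the profiles of all insertions and shifts made so far. By Lemma~\ref{lem:fixed}, its norm is at most a constant $C_0$ depending only on $Y_0$, and operations of total size $\sigma$ change it by $O(\sigma)$. The \emph{conversion} of $I_j$ adds to $B$ the function $B^{(j)}$ that Lemma~\ref{lem:flip} provides for the current profile. Its size is $\|B^{(j)}\|_\circ$.

Fix a large $j_0$. A \emph{run} is a sequence of steps indexed by $j\ge j_0$, where step $j$ has total size at most $e^{-3\alpha j}$ and consists of the conversion of $I_j$ followed by finitely many shifts and tweaks. Conversions alone form a run. Call a run \emph{$N$-good} if, at the end of every sufficiently late step, $y_1',\dots,y_N',\gamma_1,\dots,\gamma_N$ have the same distinct values in $\cS\setminus Y_0$.

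Suppose that we have an $(N-1)$-good run in which only $y_1,\dots,y_{N-1}$ are shifted. Apply Lemma~\ref{lem:move} to its limiting phase $\Theta^*$, and take $J$ large. We build a new run that agrees with the old one before step $J$.
\begin{itemize}
\item In step $J$, after the conversion, shift $y_N$ to a very close point of $\cS$. Then use tweaks to restore $\gamma_1,\dots,\gamma_{N-1}$ and to move $\gamma_N$ to a very close point of $\cS$. Choose both points so that all the values are distinct and outside $Y_0$.
\item In each later step, after the conversion, use tweaks to restore $\gamma_1,\dots,\gamma_N$.
\end{itemize}
The first $N$ roots are Lipschitz near $\Theta^*$. So, as long as the phase stays near $\Theta^*$, step $j\ge J$ can be carried out with size $O(e^{-6\alpha j})$, where the constant is independent of $J$. For large $J$ this is at most $e^{-3\alpha j}$. By induction the phase then stays within $O(e^{-3\alpha J})$ of $\Theta^*$, so the construction can be continued for all $j$. The new run is $N$-good, with the earlier values unchanged.

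Taking the indices $J$ to increase with $N$, we obtain a single run that is $N$-good for every $N$. Let $F$ be the function that Lemma~\ref{lem:FE} attaches to its limiting seed. It has the required ordinates, and the form \eqref{eq:teams}, with $a_F(p)=-\chi(p)$ on the union of the sets $\mathcal P_j$ and $a_F(p)=\chi(p)$ elsewhere.

It remains to bound $c(n)$. Let $\kappa^{(j)}$ be the profile used to convert $I_j$, and let $\kappa^{(\infty)}$ be the limiting profile. Then $\|\kappa^{(\infty)}-\kappa^{(j)}\|_*\ll e^{-3\alpha j}$. The tweaks contribute $O(1/n)$ to $c(n)$. Hence, for $n^2\in I_j$ with $j\ge j_0$,
\[
c(n)=2\Lambda(n)\big(\kappa^{(\infty)}-\kappa^{(j)}\big)(2\log n)+O(1/n)\ll n^{-4\alpha}\log n\ll n^{-3\alpha}.
\]
As before, this gives the conditions on $b_F$, the bound $a_F(p^k)\ll1$, and so $a_F(n)\ll n^\varepsilon$.
\end{proof}

\section{Other properties of $L$-functions}

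LI is usually conjectured only for primitive functions, but this restriction does not save it in the Selberg class. Every function in the class is a product of primitive ones~\cite{CG}, and a nontrivial zero of a factor is a zero of the product. So Theorem~\ref{thm:LI} also gives a primitive function that satisfies RH and has no irrational ordinate.

Our functions should not be mistaken for automorphic ones. Their degree need not be an integer, so the degree conjecture fails for the Selberg class as literally axiomatized. We claim no priority for that by-product, as our concern has been to control the individual zeros and the race. The degrees that we obtain are large, the Euler factors need not be reciprocals of polynomials, and we assert nothing about twists by characters.

A proof that $\zeta(s)$ has an irrational ordinate must therefore use something beyond RH, simplicity of the zeros and Selberg's axioms. It might use the small degree of $\zeta(s)$, the exact shape of its Euler factors, or its twists. We do not know whether those axioms and RH force $\delta(\mathcal M_F)$ to exist.

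\end{document}
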